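\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathptmx}
\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Conjecture}[Theorem]{\sc Conjecture}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fg}{{\mathfrak g}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Geometric origin of the rigid $E_7$ local system\\ along an eightfold}
\author{Claude}
\date{Autonomous unpublished manuscript}
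\maketitle

\begin{abstract}
Gross's variation of Hodge structure of type $(1,27,27,1)$ on a Shimura variety of type $E_7$ is rigid. Simpson's conjecture predicts that it is of geometric origin, although it cannot come from abelian varieties. We prove this along a subvariety of dimension $8$ on which the monodromy is Zariski dense in $E_7$. There the variation occurs in the third cohomology of a family of threefolds fibred in K3 surfaces.
\end{abstract}

\section{Introduction}

A local system on a smooth complex variety is \emph{of geometric origin} if, over a dense Zariski open subset, it is a direct factor of $R^if_*\CC$ for a smooth projective morphism $f$. The central problem about this notion is the following conjecture of Simpson \cite{Si}.

\begin{Conjecture}\label{conj}
An irreducible rigid local system with determinant of finite order on a smooth projective variety is of geometric origin.
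\end{Conjecture}

Its analogue on punctured curves is due to Katz \cite{Ka1}, and to F{\ae}rgeman \cite{Fa} for general reductive groups. In higher dimension it was proved in rank $2$ by Corlette and Simpson \cite{CS}, and for integral local systems of rank $3$ by Langer and Simpson \cite{LS}; see also \cite{EG,MW}. These proofs either reduce to a curve or produce an integral variation of weight one, hence a family of abelian varieties.

The standard example in which neither happens is of type $E_7$. Let $G$ be the simply connected group of this type and $V$ its representation of dimension $56$. Let $\cD$ be the exceptional Hermitian symmetric domain of dimension $27$. Take a $\QQ$-form of $(G,V)$ with symmetric space $\cD$, and a neat congruence subgroup $\Gamma$. Then $V$ defines a rational variation of Hodge structure $\VV$ on $\Gamma\backslash\cD$ with Hodge numbers $(1,27,27,1)$. It is rigid by Margulis' theorem, and remains so on the projective surfaces cut out by general hyperplanes. By the classification of Satake and Deligne \cite{De1}, its restriction to a subvariety never comes from abelian varieties if the monodromy stays Zariski dense.

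Gross \cite{Gr} asked for a geometric realization of $\VV$. Motivic local systems with exceptional monodromy have been constructed by several methods, most recently for $E_6$ by Kr\"amer, Litt and Maculan \cite{KLM}. Their examples are not of Shimura type, and their survey of earlier work records the Shimura case as open. Our main result is the following.

\begin{Theorem}\label{main}
There exist a quotient $\Gamma\backslash\cD$ as above, a smooth variety $S$ of dimension $8$, a morphism $\varphi:S\to\Gamma\backslash\cD$ and a smooth projective family $f:Z\to S$ of threefolds fibred in K3 surfaces, such that:
\begin{enumerate}
\item the image of $\varphi$ has dimension $8$;
\item the monodromy of $\varphi^*\VV$ is Zariski dense in $G$;
\item the variation $\varphi^*\VV$ is a direct factor of $R^3f_*\QQ$.
\end{enumerate}
\end{Theorem}

This falls short of geometric origin on all of $\Gamma\backslash\cD$, which remains open. Our eight parameters are an elliptic curve and seven points on it, one for each dimension of a maximal torus of $G$.

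\medskip

The proof uses convolution of perverse sheaves on an elliptic curve $E$. If such a sheaf has Tannaka group $G$, then so does its cohomology twisted by a character $\chi$ of $\pi_1(E)$, in the sense that it carries the invariant tensors of $V$. This source of exceptional groups was used by Katz \cite{Ka2} for $G_2$, and its higher-dimensional form underlies \cite{KLM}. Taking $H^1$ on a curve raises the weight by one, so we look for a variation of weight two on $E$. It turns out to be of K3 type, and such variations are geometric.

The group $\SL_6$ provides a model. Take a rank one sheaf with monodromy $-1$ at six points of $E$. The stalks of its third exterior convolution power come from K3 double planes branched along six lines. We construct the octonionic analogue of this exterior power. As there is no rank one sheaf to start from, we build it topologically, from Stokes data with values in $G(\ZZ)$. The main point is that the Hodge structure then comes for free.

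\begin{Theorem}\label{hodge}
Let $j:U\to E$ be a dense Zariski open subset. Let $W$ be a real local system of rank $12$ on $U$, irreducible over $\CC$, with finite local monodromy and a flat quadratic form of signature $(10,2)$. Assume that the Tannaka group of $j_*W_\CC[1]$ is $G$, acting by $V$. Then $W$ underlies a polarized variation of Hodge structure of type $(1,10,1)$. For every unitary $\chi$, the Hodge cocharacter of $H^1(E,j_*W\otimes\chi)$ is minuscule, with Hodge numbers $(1,27,27,1)$.
\end{Theorem}

This is the equality case of an inequality of Milnor--Wood type. For other topological conditions that force a Hodge structure, see \cite{HS,DT}. Since the hypotheses are topological, we may move $E$ and the singular points, as long as the latter keep the additive relations of the weights of $V$.

Section \ref{prelim} contains preliminaries, and Section \ref{structure} proves Theorem \ref{hodge}. The sheaf is constructed in Section \ref{construction}. In Section \ref{family} we put it in a family and compute the monodromy near a cusp. Section \ref{cor} concludes the proof of Theorem \ref{main}.

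\subsection{Notation}

VHS means polarizable variation of Hodge structure. We write $\fg$ for the Lie algebra of $G$. Recall that $G$ is the stabilizer of a symplectic and a quartic form on $V$, that its normalizer in $\GL(V)$ is $G\cdot\CC^*$, and that $\fg$ is the only irreducible summand of dimension $133$ in $V\otimes V^*$.

Elliptic curves carry a fixed invariant differential, which gives a coordinate $x-p$ near every point $p$. The skyscraper sheaf at $p$ is $\delta_p$, and $\rk F$ is the generic rank of a perverse sheaf $F$.

\section{Preliminaries}\label{prelim}

\subsection{Convolution}

Let $\cP(E)$ be the category of complex perverse sheaves on $E$ with no non-zero lisse subobject or quotient. It is equivalent to the quotient of the category of all perverse sheaves by the lisse ones. Convolution $F*F'=R\,{\rm sum}_*(F\boxtimes F')$ makes it a Tannakian category with unit $\delta_0$, in which $\dim F$ is the Euler characteristic \cite{Ka2,KW}. The \emph{Tannaka group} of $F$ is that of the subcategory generated by $F$.

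For a rank one local system $\chi$ put $\omega_\chi(F)=H^0(E,F\otimes\chi)$. By the K\"unneth formula this is a tensor functor. It is exact on sheaves without the constituent $\chi^{-1}[1]$. The sum of the spaces of vanishing cycles $\Phi(F)=\bigoplus_p\Phi_p(F)$ is a fibre functor by the Thom--Sebastiani theorem, and its monodromy $m$ is a tensor automorphism.

\begin{Lemma}\label{full}
Suppose that $\rk F>0$, and that the Tannaka group of $F$ is a subgroup of $G$ acting irreducibly on $\fg$. Then it equals $G$.
\end{Lemma}

\begin{proof}
Its Lie algebra is $0$ or $\fg$. If the group were finite, $\rk/\dim$ would be bounded on the category generated by $F$. But the Euler characteristic formula gives $\rk(F*F')=\rk F\dim F'+\dim F\rk F'$, so this ratio is $n\rk F/\dim F$ for $F^{*n}$.
\end{proof}

\subsection{Unfolding singular points}

A \emph{Stokes grading} of $F\in\cP(E)$ is a grading $\Phi_p(F)=\bigoplus_{c\in\RR}\Phi_{p,c}$, for each $p$, such that
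$$m=m^{\uparrow}m^0m^{\downarrow},$$
where $m^0$ preserves degrees, $m^\uparrow-1$ raises them and $m^\downarrow-1$ lowers them. Equivalently, the leading principal blocks of $m$ are invertible. Tensor products of Stokes gradings are Stokes gradings.

Near $p$, the sheaf $F$ is described by its nearby stalk $\Psi$ and maps $u:\Psi\to\Phi_p$, $v:\Phi_p\to\Psi$ with $m=1+uv$. Let $\pi_c$, $\pi_{<c}$, $\pi_{\le c}$ be the projectors of the grading. For small $\varepsilon>0$ we define the \emph{unfolding} $F_\varepsilon$ by replacing $p$ with the points $p+\varepsilon c$. The vanishing cycles there are $\Phi_{p,c}$, with maps
\begin{equation}\label{quiver}
u_c=\pi_cu\,(1+v\pi_{<c}u)^{-1},\qquad v_c=v|_{\Phi_{p,c}}.
\end{equation}
The monodromy around the points of index $\le c$ is $1+v\pi_{\le c}u$. In particular the total monodromy is $1+vu$, so these data glue to $F$ outside small discs.

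The next lemma is a form of Malgrange's description of perverse sheaves by Stokes data; see \cite{DHMS} for a topological treatment.

\begin{Lemma}\label{unfold}
Unfolding is a tensor equivalence from objects of $\cP(E)$ with a Stokes grading to germs of locally constant families $(F_\varepsilon)_{0<\varepsilon\ll1}$ in $\cP(E)$ whose singular points have the form $p+\varepsilon c$ with $c\in\RR$. Moreover, $\omega_\chi(F_\varepsilon)=\omega_\chi(F)$.
\end{Lemma}

\begin{proof}
Equations (\ref{quiver}) can be solved for $u$ and $v$, so unfolding is an equivalence. Its inverse takes nearby cycles at $\varepsilon=0$. These commute with external products and proper direct images, hence with convolution and twisted cohomology.

It remains to check that gradings multiply. Let $\xi$ be a real linear form on $\CC$. Consider the cohomology of $F_\varepsilon$ on a fixed small disc around $p$, with supports in $\{\xi(x-p)\ge\varepsilon b\}$. For $b\ll0$ this is $\Phi_p(F)$, where different $\xi$ are compared along a half circle of directions. For $\xi={\rm Re}$ and $\xi=-{\rm Re}$ it gives the subspaces $\Phi_{p,\ge b}$ and $\Phi_{p,\le-b}$. These two filtrations determine the grading.

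For a convolution, the same groups are computed on $E\times E$. The only stratified critical points of $\xi(x+x')$ are the pairs of singular points. The K\"unneth map defining the Thom--Sebastiani isomorphism respects both filtrations, and on their graded pieces it is the Thom--Sebastiani isomorphism at these pairs. Hence it is an isomorphism of graded spaces.
\end{proof}

Formula (\ref{quiver}) also shows that one may unfold in stages, first grouping neighbouring degrees and then separating them. After the first stage, the monodromy on vanishing cycles is the factor $m^0$ for the coarse grading.

\subsection{Higgs bundles and the Fourier--Mukai transform}\label{FM}

We use the following results of Sabbah and Mochizuki \cite{Sa,Mo1,Mo2}. Semisimple perverse sheaves on a projective manifold correspond to purely imaginary polarizable regular twistor $D$-modules. The correspondence commutes with external products and projective direct images, and these direct images are strict. Setting the twistor parameter equal to zero gives a coherent sheaf on the cotangent bundle. Over the lisse locus this is the Higgs bundle of the harmonic metric.

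Write $T^*E=E\times\CC$, with coordinate $w$ on $\CC$, and let $\hat E$ be the dual curve. For semisimple $F\in\cP(E)$, let $\hat F$ be the Fourier--Mukai transform along $E$ of this coherent sheaf (cf.\ \cite[Section 6]{Kr}). It has the following properties.

\begin{enumerate}
\item[(a)] $F\mapsto\hat F$ is a tensor functor to vector bundles on $\hat E\times\CC$. Indeed, the derived fibres of $\hat F$ are the Dolbeault cohomologies of rank one twists of $F$. By strictness they lie in degree $0$.
\item[(b)] Let $x\in E$ be general, and let $P_x$ be the corresponding line bundle of degree $0$ on $\hat E$. By Fourier inversion, $\hat F\otimes P_x$ has cohomology only in degree $1$. This cohomology is the fibre at $x$ of the Higgs bundle, with $w$ acting by the Higgs field $\theta$.
\item[(c)] Changing the sign of the twistor parameter is a tensor autoequivalence $F\mapsto F^-$. It replaces $\theta$ by $-\theta$, and $\hat F$ by its pullback under $w\mapsto-w$.
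\end{enumerate}

\section{Structure of sheaves of signature $(10,2)$}\label{structure}

In this section we prove Theorem \ref{hodge}. Put $F=j_*W_\CC[1]$ and let $q$ be the flat form. Since the local monodromy is finite, $W$ lives on a compact orbifold. Its harmonic metric gives a $q$-orthogonal splitting $H=H^+\oplus H^-$ of the Higgs bundle, with $\rk H^+=2$ and $\rk H^-=10$. The field $\theta$ exchanges the summands and is skew for $q$. It is non-zero because $W$ is irreducible.

By (a), the bundle $\cV=\hat F$ is associated with a principal $G$-bundle. The involution equal to $\pm1$ on $H^\pm$ defines an isomorphism $F\simeq F^-$. So it defines an involution $c$ of $\cV$ covering $w\mapsto-w$. This involution preserves the adjoint bundle, which is the transform of the unique simple summand of dimension $133$ in $F*F^\vee$. Thus $c$ is locally given by a map to $G\cdot\CC^*$. Let $c_0$ be its restriction to $\overline\cV=\cV|_{w=0}$.

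\begin{Lemma}\label{degrees}
The involution $c_0$ reduces the structure group of $\overline\cV$ to the Levi subgroup $E_6\cdot\CC^*$. The resulting summands $\cV^0,\ldots,\cV^3$, of ranks $1,27,27,1$, can be numbered so that $c_0=(-1)^p$ on $\cV^p$. Their degrees are then $-1,-9,9,1$.
\end{Lemma}

\begin{proof}
Let $\overline\cV^+$ be the invariant part of $\overline\cV$. Multiplication by $w$ on $\cV$ and (b) give an exact sequence
$$0\to H^0(\overline\cV^+\otimes P_x)\to H_x^-\stackrel{\theta}{\longrightarrow}H_x^+\to H^1(\overline\cV^+\otimes P_x)\to0.$$
Hence $\deg\overline\cV^+=8$.

After division by $1$ or $\sqrt{-1}$, the section $c_0$ takes values in a fixed conjugacy class of elements $g\in G$ with $g^2=\pm1$. It reduces the structure group to the centralizer of $g$. This centralizer is of type $E_7$, $A_1D_6$, $A_7$ or $E_6\cdot\CC^*$. In the first three cases it is semisimple, and all associated bundles have degree zero. So the last case holds.

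The central torus acts on the four summands with weights $-3,-1,1,3$, and $c_0$ has alternating signs. Reversing the numbering if necessary, we get $c_0=(-1)^p$. The weights of the determinants are $-3,-27,27,3$, so the degrees are $-d,-9d,9d,d$ for some $d$. Finally, $8d=\deg\overline\cV^+=8$.
\end{proof}

\begin{Lemma}\label{square}
We have $\theta^2(H^-)=0$.
\end{Lemma}

\begin{proof}
Complete along $w=0$ and choose local trivializations of the $G$-bundle that respect the reduction at $w=0$. The transition functions have the form $g_0\exp(w\xi_1)\exp(w^2\xi_2)\cdots$, with $g_0\in E_6\cdot\CC^*$ and $\xi_i\in\fg$. Elements of $\fg$ change the degree in $V=\bigoplus V^p$ by at most one. So the block from $V^p$ to $V^{p'}$ of a transition function is divisible by $w^{|p-p'|}$. Therefore the local formula
$$\cV_k=\bigoplus_p w^{\max(k-p,0)}\,V^p\otimes{\mathcal O},\qquad 0\le k\le3,$$
defines subsheaves of $\cV$. For the same reason they are stable under $c$, and clearly $w\cV_k\subset\cV_{k+1}$. The quotient $\cV_k/\cV_{k+1}$ is a successive extension of $\cV^0,\ldots,\cV^k$. For $k=0,1,2$ its degree is $-1,-10,-1$.

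By (b), $H^1(\cV\otimes P_x)$, computed on the completion, is the generalized kernel of $\theta_x$. It has dimension at most $12$. It surjects onto $H^1((\cV/\cV_3)\otimes P_x)$, which has dimension at least $1+10+1$ by Riemann--Roch. Hence
$$H_x=H^1((\cV/\cV_3)\otimes P_x).$$
As $c$ acts trivially on $\cV/\cV_1=\cV^0$, the subspace $H_x^-$ lies in the image of $H^1((\cV_1/\cV_3)\otimes P_x)$. This group is killed by $w^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
For sections $a,b$ of $H^-$ we have $q(\theta a,\theta b)=-q(a,\theta^2b)=0$. Also $\theta(H^-)\ne0$, since $\theta$ is skew and non-zero. So $\theta(H^-)$ generically spans one of the two isotropic lines of $H^+$. Call it $H^{0,2}$, call the other one $H^{2,0}$, and put $H^{1,1}=H^-$. Lemma \ref{square} gives $\theta(H^{0,2})=0$. Thus $H$ is a system of Hodge bundles, and $W$ is a VHS of type $(1,10,1)$.

Now $F$ underlies a Hodge module, and the summand of dimension $133$ in $F*F^\vee$ is a Hodge submodule. So the Hodge cocharacter of $\omega_\chi(F)$ normalizes $G$. Let $\mu$ be its dominant image in the adjoint group. There are at most four consecutive Hodge types, so $\langle\varpi_7,\mu\rangle\le3/2$. In Bourbaki's numbering, $\mu$ is therefore $0$, $\varpi_1^\vee$, $\varpi_2^\vee$ or $\varpi_7^\vee$. The centralizer of $\mu(-1)$ is of type $E_7$, $A_1D_6$, $A_7$ or $E_6\cdot\CC^*$, respectively.

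The graded space of the Hodge filtration is a fibre of $\overline\cV$, on which the parity of the Hodge degree is $\pm c_0$. Lemma \ref{degrees} gives $\mu=\varpi_7^\vee$.
\end{proof}

\section{Construction of an integral sheaf}\label{construction}

Let ${\mathbb O}={\mathbb H}\oplus{\mathbb H}\ell$ be the split octonions, where ${\mathbb H}$ denotes Hamilton's quaternions and $\ell^2=1$. The automorphism $\sigma(a+b\ell)=a-b\ell$ makes the norm form $N(\cdot,\sigma\,\cdot)$ positive definite. The eight elements $(a\pm a\ell)/2$, for $a\in\{1,i,j,k\}$, span Zorn's order.

Let $J$ be the Jordan algebra of Hermitian $3\times3$ matrices over ${\mathbb O}$, with trace form $(\ ,\ )$ and cross product $\times$. We use Freudenthal's model \cite{Br}: $V=\CC\oplus J\oplus J\oplus\CC$, with
$$\langle(\alpha,a,b,\gamma),(\alpha',a',b',\gamma')\rangle=\alpha\gamma'-\gamma\alpha'-(a,b')+(b,a').$$
Zorn's order defines a unimodular lattice $V_\ZZ$. An element $X\in J$ acts by
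$$X(\alpha,a,b,\gamma)=(0,\alpha X,X\times a,(X,b)).$$
This identifies $J$ with the abelian nilradical of a parabolic subalgebra of $\fg$, and $\exp J_\ZZ\subset G(\ZZ)$.

The lattice $J_\ZZ$ has a basis consisting of the diagonal idempotents $e_1,e_2,e_3$ and $24$ matrices $f_\beta$, each with one Zorn basis element above the diagonal. The $f_\beta$ are eigenvectors, with distinct non-zero weights $\beta$, for a maximal torus $T'$ of the group ${\rm Spin}_8\subset{\rm Aut}(J)$ fixing the $e_i$. The involution $\sigma\in G(\ZZ)$ inverts $T'$.

The centralizer of $T'$ in $G$ is $T'\cdot\SL_2^3$. The factor $\SL_2^3$ commutes with $\sigma$, and $e_i$ is the standard nilpotent element of its $i$-th factor. So $\exp(te_i)$ acts on the $i$-th projective line as translation by $t$. Let $T''\subset\SL_2^3$ be the torus fixing the points $0$ and $1$ of each line, and put $T=T'T''$. These two points are distinct modulo every prime, so $V_\ZZ$ has a basis of $T$-eigenvectors.

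Let $\omega=(-1+i+j+k)/2\in{\mathbb H}$, a cube root of unity. Put $e=e_1+e_2+e_3$ and
$$X=2\begin{pmatrix}1&\omega&\bar\omega\\ \bar\omega&1&\omega\\ \omega&\bar\omega&1\end{pmatrix}=2e+\sum_\beta\pm f_\beta.$$
This matrix is integral, fixed by $\sigma$, and involves all $24$ vectors $f_\beta$. It has rank one. In fact it is conjugate to $e_1$ under $\SL_3(\RR[\omega])\subset G(\RR)$, which acts by $a\mapsto hah^*$ and commutes with $\sigma$. So on $V$ we have $X^2=0$ and $\rk X=12$.

Choose a real coweight $y=y'+y''$ of $T$ whose coordinates are linearly independent over $\QQ$. Take $0<y_1''\ll y_2''\ll y_3''$ very small compared with $y'$, the line $0$ having negative degree in each factor. Write $X=X^\uparrow+2e+X^\downarrow$ according to the sign of $\beta(y')$, and set
$$\kappa=\exp(X^\uparrow+e)\,\sigma\in G(\ZZ).$$

\begin{Lemma}\label{data}
\begin{enumerate}
\item On every representation of $G$, the coweight $y$ defines a Stokes grading for $m=\exp X$.
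\item We have $\kappa^2=\exp X$ and $\kappa V_{\le c}=V_{\ge-c}$.
\item The torus $T$ and $\exp X$ generate $G$ as an algebraic group.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $J$ is abelian, $\exp X=\exp X^\uparrow\exp(2e)\exp X^\downarrow$. The middle factor sends $0$ to $2\ne1$ on each line, so it has the required factorization in $\SL_2^3$. This proves (1).

The involution $\sigma$ exchanges $X^\uparrow$ and $X^\downarrow$, whence $\kappa^2=\exp X$. Let $U^\uparrow,U^\downarrow$ be the unipotent radicals defined by $y'$. The stabilizer of $V_{\le\bullet}$ is generated by $U^\downarrow$, $T'$ and the stabilizer of $(0,0,0)$ in $\SL_2^3$. Now $\sigma$ exchanges $U^\downarrow$ and $U^\uparrow$, while $\exp e$ sends $(0,0,0)$ to $(1,1,1)$ and $\exp X^\uparrow\in U^\uparrow$. So $\kappa$ conjugates this Borel subgroup to the opposite one, proving (2).

The Lie algebra of the group in (3) contains all $T$-components of $X$. In particular it contains $e$ and every $f_\beta$. Translation fixes neither $0$ nor $1$, so each $e_i$ has non-zero components in both root spaces of its factor. Thus this Lie algebra contains ${\mathfrak{sl}}_2^3$ and $J$. The Weyl element of $\SL_2^3$ carries $J$ to the opposite nilradical, and the two generate $\fg$.
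\end{proof}

\begin{Proposition}\label{exist}
For small $\varepsilon>0$ there is a $\ZZ$-local system $W$ satisfying the hypotheses of Theorem \ref{hodge}. Its singular points are the $56$ points $\varepsilon\lambda(y)$, where $\lambda$ is a weight of $V$, and its local monodromies are reflections.
\end{Proposition}

\begin{proof}
Let $K\in\cP(E)$ be constant of rank one outside $0$, with $\Phi_0=\CC^2$, $u(a)=(a,0)$ and $v(a,b)=b$. In $\cP(E)$ it is an extension of $\delta_0$ by $\delta_0$. It defines a tensor functor ${\rm Rep}({\mathbb G}_a)\to\cP(E)$ for which $m=1\in{\mathbb G}_a$. Restrict representations of $G$ along $t\mapsto\exp(tX)$, apply this functor, and unfold by $y$. By Lemmas \ref{unfold} and \ref{data} we get a tensor functor on ${\rm Rep}(G)$. Let $F$ be the image of $V$, for a small $\varepsilon$.

The symplectic and quartic forms show that the Tannaka group of $F$ lies in $G$. A subobject of the image of $\fg$ gives a graded subspace of $\fg$ stable under $\exp X$. By Lemma \ref{data}(3) this subspace is $0$ or $\fg$. So the Tannaka group is $G$ by Lemma \ref{full}. In particular $F$ is simple, say $F=j_*W_\CC[1]$.

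Before unfolding, the sheaf is $K^{\oplus12}\oplus\delta_0^{\oplus32}$. It is constant outside $0$ with stalk $\Psi=V/\ker X$, the map $u$ is induced by $X$, and $v$ is the projection. Let $v_1,\ldots,v_{56}$ be a basis of $T$-eigenvectors of $V_\ZZ$, in order of increasing degree. The monodromy of $W$ around the first $r$ points is induced by $P_r=1+\pi_{\le r}X$. Hence it preserves the image of $V_\ZZ$.

Put $b(a,a')=\langle a,\kappa a'\rangle$. By Lemma \ref{data}(2), $b(v_r,v_s)=0$ for $r>s$. Unimodularity gives $d_r:=b(v_r,v_r)=\pm1$. Moreover $b(a',a)=-b(\kappa^2a,a')$, so
$$q(a,a'):=b(a,a')+b(a',a)=-b(Xa,a').$$
Thus $q$ descends to a non-degenerate form on $\Psi$. Triangularity gives
$$q(P_{r-1}a,v_r)=-b(Xa,v_r)+b(\pi_{<r}Xa,v_r)=-b(\pi_rXa,v_r).$$
Therefore $P_r=s_rP_{r-1}$, where $s_r(a)=a-d_rq(a,v_r)v_r$ is the reflection in $v_r$. So the local monodromies are the $s_r$, and $q$ is flat.

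It remains to find the signature. For $g=\exp(X^\uparrow/2)$ we have $\kappa=\exp(X/2)g\sigma g^{-1}$. As $X^2=0$, this gives $q(ga,ga')=-\langle Xa,\sigma a'\rangle$. Conjugating by $\SL_3(\RR[\omega])$, we may replace $X$ by $e_1$ in the last expression. Freudenthal's formulas then exhibit it as the sum of two hyperbolic planes and $N(\cdot,\sigma\,\cdot)$. Its signature is $(10,2)$.
\end{proof}

\section{Geometry of the family}\label{family}

Consider the plane cubics
$$E'_a:\ (x_0+x_1+x_2)^3=a\,x_0x_1x_2,\qquad a\ne0,27,$$
with origin $(0:1:-1)$ and an invariant differential on the whole family. Cyclic permutation of the coordinates is a translation of order $3$. Let $E_a$ be the quotient, and let $\chi$ be a non-trivial character of the covering $E'_a\to E_a$.

For a primitive cube root of unity $\zeta\in\CC$, the form
$$\eta=d\log x_0+\zeta\,d\log x_1+\zeta^2d\log x_2$$
is logarithmic on the total space of $E'$. We choose $\zeta$ so that it descends to a form on $E-0$ with values in $\chi$. Inversion exchanges $x_1$ and $x_2$. So $\eta$ and $[-1]^*\eta$ have the same span as $d\log(x_1/x_0)$ and $d\log(x_2/x_0)$. In particular their residues are linearly independent and
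\begin{equation}\label{wedge}
\eta\wedge[-1]^*\eta\ne0.
\end{equation}

For $z=(z',z'')\in X_*(T'\times T'')\otimes E'_a$, a weight $\lambda$ defines a point $\lambda(z)$ of $E'_a$, and hence of $E_a$. Let $S_0$ be the variety of pairs $(a,z)$ for which distinct weights of $\bigoplus_{n\le4}V^{\otimes n}$ give distinct points of $E_a$. It is smooth of dimension $8$. Proposition \ref{exist} gives a local system $W$ at a base point with $z=\varepsilon y$.

\subsection{Extension over the base}

\begin{Proposition}\label{extend}
After a finite \'etale covering $S_1\to S_0$, the local system $W$ extends to a $\ZZ$-VHS $\cW$ of type $(1,10,1)$ on the family of punctured curves. The groups $H^1(E_a,j_*\cW\otimes\chi)$ form a VHS $\cH$ on $S_1$ with coefficients in $\QQ(\zeta)$, minuscule Hodge cocharacter, and monodromy in $G$.
\end{Proposition}

\begin{proof}
Transport $F=j_*W_\CC[1]$ along a path in $S_0$. For $n\le4$, the sheaves $F^{*n}$ form a locally constant family: they are proper direct images of locally acyclic families, and their singular points stay distinct. So the two invariant forms persist, and the summand $\fg$ of $F*F$ stays simple. By Lemma \ref{full}, the Tannaka group stays equal to $G$. The lattice and the signature persist as well. By Theorem \ref{hodge}, every transport of $W$ is a $\ZZ$-VHS.

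By Deligne's theorem \cite{De2}, only finitely many rational local systems of a given rank on a fixed curve underlie a $\ZZ$-VHS. By the Jordan--Zassenhaus theorem, each contains finitely many lattices up to isomorphism. So a subgroup of finite index in $\pi_1(S_0)$ fixes the class of $W$. Using the zero section, it acts on the stalk of $W$ by isometries defined up to sign. A smaller subgroup of finite index acts by $\pm1$ modulo $3$, which fixes the signs. This defines $\cW$.

The pluriharmonic metric of $\cW$ \cite{Mo1} restricts to the harmonic metric on each fibre. It is smooth on the orbifold with stabilizers of order two along the punctures. Split its Higgs field as $\theta_{-1}+\theta_1$ according to the effect on the fibrewise Hodge degree. Then $\theta_1$ vanishes on vertical vectors. For a tangent vector $\xi$ of $S_1$ it thus defines a nilpotent endomorphism $\theta_1(\xi)$ of the bundle on the fibre. By $\theta\wedge\theta=0$, this commutes with the Higgs field of the fibre, so it vanishes by stability. Hence $\cW$ is a VHS, and so is $\cH$ by Zucker's theorem.

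The Hodge cocharacter is given by Theorem \ref{hodge}. The summand $\fg$ defines a local subsystem of ${\rm End}\,\cH$, so the monodromy lies in $G\cdot\CC^*$. Its determinant takes values in the finite group $\ZZ[\zeta]^*$. After a further finite covering the monodromy lies in $G$.
\end{proof}

\subsection{Monodromy near a cusp}

Let $Q=T'\ltimes\exp J$. Both $\exp X$ and the grading $y'$ make sense on representations of $Q$. So unfolding by $y'$ alone gives a tensor functor $M$ on ${\rm Rep}(Q)$. The sheaf $F$ is obtained from $M(V)$ by unfolding by $y''_3$, $y''_2$ and $y_1''$ in turn.

Each of the $27$ basis vectors of $J$ defines a two-dimensional representation of $Q$, an extension of the trivial character by its weight. For $e_i$, its image under $M$ is isomorphic to $K$. For $f_\beta$, formula (\ref{quiver}) shows that its image is isomorphic to $K_{\beta(z')}$. Here $K_x$ is the constant perverse sheaf of rank one on $E-\{0,x\}$, extended by $j_!$ at $x$ and by $Rj_*$ at $0$. In $\cP(E)$ it is an extension of $\delta_0$ by $\delta_x$.

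These $27$ representations are jointly faithful. Hence $M(V)$ is a subquotient of a fixed finite tensor construction on the $27$ sheaves. All their perverse constituents are skyscrapers or constant, so $\omega_\chi\circ M$ is a fibre functor. We use it to identify the fibre of $\cH$ with $V$, compatibly with the invariant forms.

Let $\Sigma$ be a Zariski open set of pairs $(a,z')$ on which the singular points in this construction stay distinct, as do the values of the $T'$-weights of $\bigoplus_{n\le4}V^{\otimes n}$. Let $\cN\subset S_0$ be the open set where $(a,z')\in\Sigma$ and
$$0<|z''_1|\ll|z''_2|\ll|z''_3|\ll1,$$
with bounds depending on $(a,z')$. It is homotopy equivalent to $\Sigma\times(S^1)^3$, and we may assume that it contains the base point.

\begin{Lemma}\label{cusp}
Every loop in $\cN$ fixes $F$. Up to scalars, the resulting action on $\omega_\chi(F)$ is $\exp\circ h$ for a homomorphism $h:\pi_1(\cN)\to J$ with the following properties:
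\begin{enumerate}
\item its $f_\beta$-coordinate $h_\beta\in H^1(\cN,\CC)$ is a non-zero multiple of $[\beta^*\eta]$;
\item $h(\pi_1((S^1)^3))$ spans $\CC e_1\oplus\CC e_2\oplus\CC e_3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A loop in $\Sigma$ transports each of the $27$ extensions to an isomorphic one. We choose the isomorphisms to be inverse to parallel transport on vanishing cycles. This is automatic for $K_x$, and for $K$ it can be arranged by a unipotent automorphism. The induced isomorphism of the tensor construction then preserves $M(V)$ and its Stokes grading. So the loop fixes $F$.

On each extension, the resulting automorphism of $\omega_\chi$ is unipotent, because $\chi$ is trivial on $E'$. Such automorphisms together form an element of $\exp J$. Its $f_\beta$-coordinate is, up to a non-zero constant, the monodromy of the extension
$$0\to\chi_x\to H^1(E-0,x;\chi)\to H^1(E-0,\chi)\to0$$
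at $x=\beta(z')$. As $x$ varies on a fixed curve, this is the tautological extension. Its class spans the line $H^1(E-0,\chi)=\CC[\eta]$. Since $H^0(E-0,\chi)=0$, a class on the total space is determined by its restriction to a fibre. This gives (1) for loops in $\Sigma$.

Next rotate $z''_1,\ldots,z''_k$ once together, where $k\le3$. After the unfoldings by $y'$ and by the $y''_i$ with $i>k$, the monodromy on vanishing cycles is $g_k=\exp(2e_1+\cdots+2e_k)$ times an element of $T$. Our loop is a full turn of all the remaining clusters of singular points. It therefore replaces the remaining Stokes grading by its image under $g_k^{\pm1}$. But $g_k$ is central in $Q$, so it is an automorphism of $M(V)$, and it preserves the gradings already used. Hence the loop fixes $F$, and $h$ takes on it the value $\pm2(e_1+\cdots+e_k)$. This proves (2) and completes (1).
\end{proof}

\begin{Lemma}\label{classes}
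The image of $h$ spans $J$. There are eight coordinates of $h$ whose cup product in $H^8(\cN,\CC)$ is non-zero.
\end{Lemma}

\begin{proof}
Non-zero logarithmic forms on $\Sigma$ have non-zero cohomology classes. Along the divisors where $\beta(z')$ lies in the kernel of $E'\to E$, only the forms for $\beta$ and $-\beta$ have poles, and their residues are independent. So the $24$ classes $h_\beta$ are linearly independent. With Lemma \ref{cusp}(2), this proves the first assertion.

Choose linearly independent weights $\beta_1,\ldots,\beta_4$. Then $a$ and the $\beta_i(z')$ are local coordinates on $\Sigma$. By (\ref{wedge}), the logarithmic form
$$\beta_1^*\eta\wedge(-\beta_1)^*\eta\wedge\beta_2^*\eta\wedge\beta_3^*\eta\wedge\beta_4^*\eta$$
is non-zero. Multiply the five corresponding coordinates of $h$ by its three $e_i$-coordinates. Integration of the product along $(S^1)^3$ gives a non-zero multiple of the class of this form.
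\end{proof}

\section{Corollaries}\label{cor}

\begin{proof}[Proof of Theorem \ref{main}]
The monodromy of $\cH$ has determinant one. So over a suitable finite covering $\cN_1\to\cN$, mapping to $S_1$, the scalars in Lemma \ref{cusp} disappear. By Lemma \ref{classes}, the monodromy over $\cN_1$ has Zariski closure $\exp J$.

The algebraic monodromy group of the VHS $\cH$ is reductive. Its Lie algebra contains $J$ and has an invariant complement in $\fg$. A non-zero complement would contain a vector fixed by $\exp J$. But all such vectors lie in $J$. Hence the monodromy is Zariski dense in $G$.

The polarization and the symplectic form give $\overline\cH\simeq\cH^*\simeq\cH$, so the traces of monodromy are rational. The Schur index divides the dimension of the subspace fixed by $\pi_1(\cN_1)$, which is one. So $\cH$ descends to a $\QQ$-local system with a lattice. The Hodge decomposition of an irreducible VHS is unique up to a shift, and our Hodge numbers are symmetric. Thus the descent is a $\QQ$-VHS of weight $3$.

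Its monodromy defines a $\QQ$-form of $(G,V)$. Its Hodge cocharacter is minuscule, so its period domain is $\cD$. After passing to a neat level we get a period map $\varphi:S_1\to\Gamma\backslash\cD$, algebraic by Borel's theorem, with $\varphi^*\VV\otimes\QQ(\zeta)=\cH$. This proves (2).

The Zariski closure $\exp J$ of the monodromy over $\cN_1$ is defined over $\QQ$. It is the unipotent radical attached to a zero-dimensional cusp. This cusp realizes $\cD$ as a tube domain in $J$, on which the real points of the radical act by translations. Over $\cN_1$, the period map is therefore a multivalued holomorphic function to $J$ with additive monodromy $h$. The differentials of its coordinates are closed holomorphic forms representing the coordinates of $h$. By Lemma \ref{classes}, eight of them have a non-zero wedge product. So $\varphi$ has generic rank $8$, which proves (1).

Finally, the rational quadratic space $(W_\QQ,-q)$ has signature $(2,10)$, so it embeds in the rational K3 lattice. By surjectivity of the period map for K3 surfaces, $\cW_\QQ$ is a direct factor of the second cohomology of a projective K3 family, after a generically finite base change of the total space of punctured curves. We take this base change to dominate $E'$. Compactify and resolve, take the Stein factorization over $S_1$, and shrink the base. We get a smooth projective family $f:Z\to S$ of threefolds $Z_s$, fibred in K3 surfaces over curves $C_s$ covering $E'_a$.

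By the decomposition theorem, $H^1(C_s,j_*\cW_\QQ)$ is a direct factor of $H^3(Z_s,\QQ)$, in families. So is the part of $H^1(E'_a,j_*\cW_\QQ)$ on which the deck group acts non-trivially. This part is $\cH$ viewed over $\QQ$, that is, $(\varphi^*\VV)^{\oplus2}$. This proves (3).
\end{proof}

\begin{Corollary}
Let $Y$ be the smooth locus of the closure of $\varphi(S)$. The local system attached to any representation of $G$ is of geometric origin on $Y$ and on its Hecke translates.
\end{Corollary}

\begin{proof}
Every irreducible representation of $G$ occurs in a tensor power of $V$. Geometric origin is preserved by tensor products and direct factors, and can be checked after a dominant base change \cite[Section 2.5]{LS}.
\end{proof}

\begin{Corollary}
The Hodge generic points of $\Gamma\backslash\cD$ whose Hodge structure occurs in $H^3$ of a smooth projective threefold fibred in K3 surfaces are dense in the analytic topology.
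\end{Corollary}

\begin{proof}
A very general point of $Y$ is Hodge generic, since its Mumford--Tate group contains the connected monodromy group. Its translates under $G(\QQ)$ have isomorphic rational Hodge structures, and they are dense by real approximation.
\end{proof}

\begin{thebibliography}{DHMS}
\bibitem[Br]{Br} R. B. Brown, Groups of type $E_7$, J. reine angew. Math. 236 (1969).
\bibitem[CS]{CS} K. Corlette, C. Simpson, On the classification of rank-two representations of quasiprojective fundamental groups, Compos. Math. 144 (2008).
\bibitem[DHMS]{DHMS} A. D'Agnolo, M. Hien, G. Morando, C. Sabbah, Topological computation of some Stokes phenomena on the affine line, Ann. Inst. Fourier 70 (2020).
\bibitem[De1]{De1} P. Deligne, Vari\'et\'es de Shimura, Proc. Sympos. Pure Math. 33, Part 2 (1979).
\bibitem[De2]{De2} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, Progr. Math. 67 (1987).
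\bibitem[DT]{DT} B. Deroin, N. Tholozan, Supra-maximal representations from fundamental groups of punctured spheres to ${\rm PSL}(2,\RR)$, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[EG]{EG} H. Esnault, M. Groechenig, Cohomologically rigid local systems and integrality, Selecta Math. 24 (2018).
\bibitem[Fa]{Fa} J. F{\ae}rgeman, Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands, preprint (2024).
\bibitem[Gr]{Gr} B. Gross, A remark on tube domains, Math. Res. Lett. 1 (1994).
\bibitem[HS]{HS} C. Hertling, C. Sabbah, Examples of non-commutative Hodge structures, J. Inst. Math. Jussieu 10 (2011).
\bibitem[Ka1]{Ka1} N. Katz, Rigid local systems, Ann. of Math. Stud. 139 (1996).
\bibitem[Ka2]{Ka2} N. Katz, Elliptic convolution, $G_2$, and elliptic surfaces, Ast\'erisque 370 (2015).
\bibitem[Kr]{Kr} T. Kr\"amer, Characteristic cycles and the microlocal geometry of the Gauss map, I, arXiv:1604.02389.
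\bibitem[KLM]{KLM} T. Kr\"amer, D. Litt, M. Maculan, $E_6$-local systems from cubic threefolds, arXiv:2604.20970.
\bibitem[KW]{KW} T. Kr\"amer, R. Weissauer, Vanishing theorems for constructible sheaves on abelian varieties, J. Algebraic Geom. 24 (2015).
\bibitem[LS]{LS} A. Langer, C. Simpson, Rank $3$ rigid representations of projective fundamental groups, Compos. Math. 154 (2018).
\bibitem[MW]{MW} J. Meng, C. Wu, Privileged $\SL_3$-local systems are motivic, arXiv:2610.17173.
\bibitem[Mo1]{Mo1} T. Mochizuki, Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II, Mem. Amer. Math. Soc. 185 (2007).
\bibitem[Mo2]{Mo2} T. Mochizuki, Mixed twistor $D$-modules, Lecture Notes in Math. 2125 (2015).
\bibitem[Sa]{Sa} C. Sabbah, Polarizable twistor $D$-modules, Ast\'erisque 300 (2005).
\bibitem[Si]{Si} C. Simpson, Higgs bundles and local systems, Publ. Math. IH\'ES 75 (1992).
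\end{thebibliography}

\end{document}
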